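\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[textwidth=14cm,hcentering]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{rmk*}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\CI}{\mathrm{CI}}
\newcommand{\FSyn}{\mathrm{FSyn}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\lci}{\mathrm{lci}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\PT}{\mathrm{PT}}
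\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\hocolim}{\operatorname*{hocolim}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathfrak m}

\title{Finite complete intersections, group completion and complex cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hilbert scheme of complete intersections of length $d$ in $\C^n$ has the homotopy type of a component of $\Omega^{2n}\MU(n)$, in a range that grows with $d$. In particular, the homotopy groups of the moduli stack of finite complete intersection $\C$-algebras of large degree are the complex cobordism groups.

We deduce that Hopkins' conjecture on the motive of $\Omega^\infty_{\mathbb T}\MGL$ holds after Betti realization, and we compute the $p$-perfection of these moduli spaces.
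\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A commutative monoid usually bears little resemblance to its group completion. The spaces $B\Sigma_d$ are aspherical, and the stable stems emerge from them only after taking a telescope and applying the $+$-construction. Ramzi and Yakerson \cite{RY} showed that for many monoids, inverting the Frobenius $p\colon M\to M$ already produces the components of $M^{\mathrm{gp}}[\frac1p]$. They used this to describe $p$-inverted $K$-theory by a telescope of vector bundles.

This paper concerns the monoid that does for cobordism what vector bundles do for $K$-theory. It is the stack $\FSyn=\coprod_d\FSyn_d$ of finite local complete intersection (lci) schemes, under disjoint union. Its motivic group completion is $\Omega^\infty_{\mathbb T}\MGL$ \cite{EHKSY}, which agrees with $\Z\times\Hilb^\lci_\infty(\A^\infty)$ up to a $+$-construction \cite{BEHKSY}. These theorems do not by themselves compute the topology of the moduli spaces, because there is no formal reason for complex realization to commute with $\Omega^\infty_{\mathbb T}$. Hopkins has conjectured that the motive of $\Omega^\infty_{\mathbb T}\MGL$ is pure Tate, which predicts that the stable cohomology of $\FSyn$ is even and torsion-free. The analogous purity statement for schemes of degree $3$ is proved in \cite{HJNTY}.

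We determine the homotopy type of these moduli spaces in a stable range, for every ambient dimension. Let $\CI_d(\C^n)$ be the complex manifold of lci subschemes of $\C^n$ of length $d$. The universal subscheme is a submanifold of $\CI_d(\C^n)\times\C^n$ of complex codimension $n$, proper over the first factor. Its Pontryagin--Thom collapse is a map
\[\PT\colon \CI_d(\C^n)\to\Omega^{2n}_d\MU(n),\]
where $\MU(n)$ is the Thom space over $BU(n)$ and the subscript denotes the component of degree $d$. For $1\leq n\leq\infty$, put
\[d_n(i)=2i+(i+1)^{1+\min(n,\sqrt i)}.\]
Our main result, proved in Section~\ref{sec:germs}, is the following.

\begin{thmx}\label{A}
For $1\leq n<\infty$ and $d\geq d_n(i)$, the map $\PT\colon\CI_d(\C^n)\to\Omega^{2n}_d\MU(n)$ is $i$-connected.
\end{thmx}

Neither a group completion nor a $+$-construction appears in this statement. Since $d_n(i)\leq d_\infty(i)$, we can let $n$ go to infinity. The result is a Barratt--Priddy--Quillen theorem for complex cobordism.

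\begin{thmx}\label{B}
For $d\geq d_\infty(i)$, there is an $i$-connected map $\FSyn_d(\C)\to\Omega^\infty_d\MU$. In particular, $\pi_j\FSyn_d(\C)\cong\pi_j\MU$ for $0<j<i$. In degrees below $i$, the integral cohomology of $\FSyn_d(\C)$ is torsion-free, with Poincar\'e series
\[\prod_{q\geq1}(1-t^{2q})^{-P(q)},\]
where $P(q)$ is the number of partitions of $q$.
\end{thmx}

This confirms the prediction above. In fact the stable homology is accounted for by Tate motives.

\begin{thmx}\label{C}
There is a map from a pure Tate motive $\bigoplus_q\Z(q)[2q]^{\oplus b_q}$ to the motive of $\Hilb^\lci_\infty(\A^\infty_\C)$ that becomes an equivalence under Betti realization.
\end{thmx}

Finally, we return to $p$-perfection. Pulling back subschemes along the finite flat map $(z_1,\dots,z_n)\mapsto(z_1,\dots,z_{n-1},z_n^p)$ gives an algebraic Frobenius $\varphi\colon\CI_d(\C^n)\to\CI_{pd}(\C^n)$.

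\begin{thmx}\label{D}
The telescope of $\CI_1(\C^n)\xrightarrow{\varphi}\CI_p(\C^n)\xrightarrow{\varphi}\CI_{p^2}(\C^n)\to\cdots$ is equivalent to $\Omega^{2n}_0\MU(n)[\frac1p]$. The $p$-perfection of $\FSyn(\C)$ is its $p$-telescope, and each of its nonzero components is equivalent to $\Omega^\infty_0\MU[\frac1p]$.
\end{thmx}

\begin{rmk*}
We do not prove Hopkins' conjecture itself. Over $\C$, it is equivalent to the vanishing of the cone of the map in Theorem~\ref{C}, and we show only that this cone has trivial Betti realization. We have also not tried to optimize $d_n(i)$.
\end{rmk*}

\subsection*{Linear overview}
Section~\ref{sec:stab} proves homological stability. Section~\ref{sec:scan} identifies the group completion with an iterated loop space of a space of germs of complete intersections. Section~\ref{sec:germs} shows that this space of germs is $\MU(n)$ and deduces Theorems~\ref{A} and~\ref{B}. Theorems~\ref{C} and~\ref{D} are proved in Sections~\ref{sec:mot} and~\ref{sec:perf}.

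\subsection*{Related work}
For reduced subschemes, the analogue of Theorem~\ref{A} is the homology equivalence of McDuff and Segal \cite{McD,Seg73,Seg79}, with $S^{2n}$ in place of $\MU(n)$. Our delooping follows their scanning method, using walls as in \cite{GRW}. Deducing stability from that of configuration spaces by stratifying is an idea used, for instance, in \cite{KMT}.

The view of $\Omega^\infty\MU$ as a classifying space for multisingularities is due to Kazarian \cite{Kaz}, following Rim\'anyi and Sz\H{u}cs \cite{RS}. Theorem~\ref{A} shows that in relative dimension zero, Hilbert schemes are finite-dimensional algebraic models for it.

The Hilbert scheme of \emph{all} subschemes of length $d$ approximates $BU(d-1)$ when $n\gg d$ \cite{HJNTY}. To our knowledge, neither stability nor the stable cohomology had been established for the lci locus.

\subsection*{Notation}
For an open set $U\subset\C^n$, we write $\CI_d(U)\subset\CI_d(\C^n)$ for the subschemes supported in $U$, and $\CI(U)=\coprod_d\CI_d(U)$. Disjoint union gives $\CI(U\sqcup V)=\CI(U)\times\CI(V)$. If $U$ is a ball, rescaling shows that $\CI_d(U)\to\CI_d(\C^n)$ is a homotopy equivalence. We write $\Conf_k$ for unordered configuration spaces.

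We use the following standard facts. The manifold $\CI_d(\C^n)$ has complex dimension $nd$. Its tangent space at $Z=V(I)$ is $\Hom(I,\cO_Z)$, which is free of rank $n$ over $\cO_Z$. For a point $x\in Z$, this tangent space surjects onto $(I/\m_xI)^\vee$. Hence the subschemes containing $x$ form a submanifold of codimension $n$, with conormal bundle $I/\m_xI$. For the same reason, the universal subscheme $\cZ_d\subset\CI_d(\C^n)\times\C^n$ is a submanifold.

The scheme $\Hilb^\lci_d(\A^n)$ is open in a vector bundle over $\FSyn_d$, and the codimension of its complement tends to infinity with $n$. It is thus smooth over $\FSyn_d$, and the homotopy type $\FSyn_d(\C)$ of the analytic stack is $\hocolim_n\CI_d(\C^n)$.

\section{Homological stability}\label{sec:stab}

Let $U\subset\C^n$ be the open unit ball and let $B$ be a ball at positive distance from it. Adding a point in $B$ is an open embedding
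\[\sigma\colon\CI_d(U)\times B\to\CI_{d+1}(\C^n),\]
whose source is homotopy equivalent to $\CI_d(\C^n)$. The main result of this section is the following.

\begin{thm}\label{thm:stab}
Each $\CI_d(\C^n)$ is simply connected. If $d\geq d_n(i)$, the relative integral homology of $\sigma$ vanishes in degrees $\leq i$.
\end{thm}

The point is that a large nonreduced part is a condition of large codimension. Let $N_e\subset\CI_e(\C^n)$ be the closed subvariety of schemes having no reduced point.

\begin{lm}\label{lm:codim}
If an irreducible component of $N_e$ has codimension $c$, then
\[e\leq c\,(c+1)^{\min(n,\sqrt c)}.\]
\end{lm}

\begin{proof}
Let $Z$ be a general point of the component, with connected components $Z_j$ of lengths $\mu_j\geq2$. Near $Z$, the Hilbert scheme is the product of the $\CI_{\mu_j}(\C^n)$, and $N_e$ is the product of the loci of schemes supported at a single point. Let $c_j$ be the codimension of the $j$-th locus at $Z_j$, so that $c=\sum_j c_j$. Let $r_j$ be the embedding dimension of $Z_j$. We have $1\leq r_j\leq n$, and by generality the embedding dimension is constant on the $j$-th locus near $Z_j$. It suffices to prove
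\[r_j^2\leq c_j\qquad\text{and}\qquad\mu_j\leq(c_j+1)^{r_j},\]
since the first inequality also shows that there are at most $c$ indices $j$.

We drop the index $j$. The Hilbert schemes are smooth over $\FSyn_\mu$, so we may compute $c$ after re-embedding $Z$ at the origin of $\C^r$. There $Z$ is locally the zero scheme of a polynomial map $f\colon\C^r\to\C^r$ of degree at most $M$, for some $M\geq\mu$. Taking zeros near the origin is a submersion from a neighbourhood of $f$ in the space of all such maps to $\CI_\mu(\C^r)$, since polynomials of degree at most $M$ span $\cO_Z$.

Let $V$ be the space of those maps that vanish at $0$. Let $\Sigma\subset V$ be the closed cone of maps of multiplicity at least $\mu$ at $0$, non-isolated zeros included. Fixing the support to be the origin imposes $r$ conditions on the one-point locus, and $V$ has codimension $r$. So $\Sigma$ has codimension $c$ in $V$ at $f$.

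The elements of $\Sigma$ near $f$ have embedding dimension $r$, so their linear parts vanish. Hence $c\geq r^2$.

Now suppose that $k^r<\mu$. The maps $(\psi(z_1),\dots,\psi(z_r))$, with $\psi$ a polynomial of degree at most $k$ vanishing at $0$, form a $k$-dimensional subspace of $V$. Its nonzero elements have multiplicity at most $k^r$, so it meets $\Sigma$ only in $0$. Every component of the cone $\Sigma$ therefore has codimension at least $k$, and $k\leq c$. This proves $\mu\leq(c+1)^r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
By the lemma, the nonreduced schemes form a subvariety of positive codimension. So $\CI_d(\C^n)$ is connected and its fundamental group is a quotient of $\pi_1\Conf_d(\C^n)$. That group is generated by exchanges of two neighbouring points. Each exchange is nullhomotopic in $\CI_d(\C^n)$, because $\CI_2$ of a ball is equivalent to $\C P^{n-1}$.

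Let $Y$ be the complement of the image of $\sigma$. By Poincar\'e--Lefschetz duality, the $j$-th relative homology group of $\sigma$ is $H_c^{2n(d+1)-j}(Y)$. Stratify $Y$ by the total length $e$ of the nonreduced points. It suffices to show that this cohomology group vanishes for each stratum $Y_e$ and each $j\leq i$.

Consider the closed subset of $Y_e$ on which some nonreduced point lies outside $U$. It consists of all schemes of length $d+1$ with nonreduced part of length $e$ not contained in $U$. Rescaling by the largest norm of a nonreduced point writes it as a product with $[1,\infty)$. So its compactly supported cohomology vanishes.

The rest of $Y_e$ maps to $N_e\cap\CI_e(U)$ by taking the nonreduced part. Put $k=d-e\geq-1$. The fibre over a scheme with support $F$ is the complement of
\[\Conf_k(U\setminus F)\times B\subset\Conf_{k+1}(\C^n\setminus F),\]
where $\Conf_{-1}$ is empty. The relative homology of this inclusion vanishes in degrees $\leq k/2$, by stability for configuration spaces of open connected manifolds \cite[Proposition A.1]{Seg79}. By duality, the fibre has $H^b_c=0$ for $b\geq2n(k+1)-k/2$.

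If $N_e$ has codimension $c$, the base has real dimension at most $2(ne-c)$. The Leray spectral sequence with compact supports now gives
\[H_c^{2n(d+1)-j}(Y_e)=0\qquad\text{for }j\leq2c+k/2.\]
If $2c>i$, this covers all $j\leq i$. Otherwise Lemma~\ref{lm:codim} gives $e\leq d_n(i)-2i$, so that $k\geq2i$, and again all $j\leq i$ are covered.
\end{proof}

\section{Group completion via scanning}\label{sec:scan}

In this section we deloop $\CI(\C^n)$. Arbitrary diffeomorphisms of $\C^n$ do not act on subschemes, so the usual stretching arguments are unavailable. We work instead with germs along real linear subspaces, for which translations and homotheties suffice.

For a sheaf of sets $\cF$ on smooth manifolds, let $|\cF|$ be the realization of its smooth singular complex. This is the restriction of the colimit-preserving functor on $\infty$-sheaves that sends a manifold to its homotopy type, and it preserves finite products; see \cite{BNV} and \cite[\S2.4]{MW}. We call a map of sheaves an \emph{equivalence} if its realization is one. We use the following properties.
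\begin{enumerate}
\item[(S1)] Realization respects smooth homotopies and filtered colimits.
\item[(S2)] If open subsheaves $\cF_t$ cover $\cF$, then $|\cF|\simeq\hocolim_S|\cF_S|$. Here $S$ ranges over nonempty finite sets of indices and $\cF_S=\bigcap_{t\in S}\cF_t$.
\item[(S3)] Homotopy classes of maps from a manifold $T$ to $|\cF|$ are concordance classes of elements of $\cF(T)$.
\end{enumerate}

\begin{defn}
Let $T$ be a manifold and $W\subset T\times\C^n$ an open set. A \emph{family} on $W$ is a collection of closed, zero-dimensional lci subspaces $Z_\tau$ of the fibres $W_\tau$ with the following property. Each point of $W$ has a neighbourhood $T'\times B\subset W$, with $B$ a ball, such that $\tau\mapsto Z_\tau\cap B$ is a smooth map $T'\to\CI(B)$.
\end{defn}

Families have closed support. They can be restricted, glued and pulled back in $T$. They can also be moved by translations and homotheties that depend smoothly on $\tau$.

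\begin{cons}
Let $x_1,\dots,x_{2n}$ be real coordinates on $\C^n$, and put $L_k=\{x_1=\dots=x_k=0\}$. Let $\cF_k(T)$ be the set of germs along $T\times L_k$ of families whose support in $T\times L_k$ is proper over $T$. The sheaf $\cF_k$ is pointed by the empty family.

The sheaf $\cF_0$ is represented by $\CI(\C^n)$. We write $\cY=\cF_{2n}$ for the sheaf of germs at the origin. Sending $Z$ and $u\in\C^n$ to the germ of $Z-u$ at the origin defines the \emph{scanning map}
\[s\colon\CI(\C^n)\to\Omega^{2n}|\cY|.\]
\end{cons}

\begin{thm}\label{thm:scan}
The scanning map is a group completion. In particular, it induces an isomorphism $\operatorname{colim}_dH_*(\CI_d(\C^n))\cong H_*(\Omega^{2n}_0|\cY|)$, where the colimit is taken along $\sigma$.
\end{thm}

Fix $k<2n$, put $x=x_{k+1}$, and let $v\in L_k$ be the corresponding unit vector. For an open interval $J$, let $\cF_k^J\subset\cF_k$ consist of the germs whose support in $L_k$ satisfies $x\in J$. For bounded intervals $J\subset J'$, the inclusion $\cF_k^J\to\cF_k^{J'}$ is homotopic to an isomorphism given by a homothety and a translation along $v$. By (S1), each $\cF^J_k\to\cF_k$ is an equivalence.

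Let $\cM(T)$ be the set of pairs $(\ell,Z)$, where $\ell\geq0$ is a smooth function on $T$ and $Z\in\cF_k(T)$ is supported in $0<x<\ell$. This is a monoid under
\[(\ell,Z)\cdot(\ell',Z')=(\ell+\ell',\,Z\sqcup(Z'+\ell v)).\]
The map $\cF_k^{(a,b)}\to\cM$ sending $Z$ to $(b-a,Z-av)$ is an equivalence. A homotopy inverse is given by replacing $\ell$ by $\ell+1$, rescaling to length $b-a$ and translating by $av$.

\begin{prop}\label{prop:deloop}
There is an equivalence $B|\cM|\simeq|\cF_{k+1}|$. Under it, the canonical map $|\cF_k|\to\Omega|\cF_{k+1}|$ sends $Z$ to the loop formed by the germs along $L_{k+1}$ of the translates $Z-uv$, $u\in\mathbb R$.
\end{prop}

\begin{proof}
For $\epsilon>0$, let $\cG^\epsilon(T)$ be the set of germs along $T\times(L_k\cap\{|x|<\epsilon\})$ of families whose support there is proper over $T\times(-\epsilon,\epsilon)$.

We claim that $\cF_{k+1}$ is the colimit of the sheaves $\cG^\epsilon$ as $\epsilon\to0$. Locally on $T$, the support of an element of $\cF_{k+1}(T)$ lies in the interior of a compact ball $K\subset L_{k+1}$. A representative is defined on a thin neighbourhood of $K$ and is empty near $\partial K$. We may extend it by the empty family to get a section of some $\cG^\epsilon$. Likewise, two sections of $\cG^\epsilon$ with the same germ agree, locally on $T$, after $\epsilon$ is decreased. This proves the claim. The restriction maps are homotopic to isomorphisms given by homotheties. Hence $\cG=\cG^1\to\cF_{k+1}$ is an equivalence.

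For $t\in(-1,1)$, let $\cG_t\subset\cG$ be the subsheaf on which the support in $L_k$ avoids the wall $x=t$. By properness these subsheaves are open. They cover $\cG$, because each $Z_\tau$ has only finitely many points over a compact interval. For $S=\{t_0<\dots<t_q\}$, cutting along the walls gives
\[\cG_S=\cG^-_{t_0}\times\cF_k^{(t_0,t_1)}\times\dots\times\cF_k^{(t_{q-1},t_q)}\times\cG^+_{t_q},\]
where $\cG^-_{t_0}$ and $\cG^+_{t_q}$ record the parts with $x<t_0$ and $x>t_q$. These two sheaves are contractible: translate along $-v$, respectively $v$, until nothing remains in $|x|<1$.

We obtain equivalences $\cG_S\to\cM^q$ to the nerve of $\cM$. They are natural in $S$, since removing an inner wall multiplies two factors and removing an outer wall forgets one.

The functor $S\mapsto[q]$ is cofinal as a functor to $\Delta^{\mathrm{op}}$. Indeed, the comma category at $[m]$ is the poset of pairs consisting of a set $S$ and a monotone map $S\to[m]$. This is the face poset of a simplicial complex with vertex set $(-1,1)\times[m]$. Any finite subcomplex lies in the star of the vertex $(t,m)$ for $t$ close to $1$, so the complex is contractible. By (S2), we conclude that $|\cG|\simeq B|\cM|$.

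The canonical map $\Sigma|\cM|\to B|\cM|$ corresponds to the map to $|\cG|$ from the homotopy pushout of $\cG^+_a\leftarrow\cF_k^{(a,b)}\to\cG^-_b$. The two contractions above are translations, which gives the stated description.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scan}]
For $k\geq1$ the space $|\cF_k|$ is connected, since a finite subscheme supported on $L_k$ can be translated off $L_k$ in the $x_1$-direction. So Proposition~\ref{prop:deloop} gives $|\cF_k|\simeq\Omega|\cF_{k+1}|$ for $1\leq k<2n$. For $k=0$ it shows that $|\cF_0|\to\Omega|\cF_1|$ is a group completion. The composite of these maps is $s$.

The monoid $|\cF_0|$ is homotopy commutative, because two balls in $\C^n$ can be exchanged by translations. Its monoid of components is $\N$, and $\sigma$ is multiplication by the generator. The last assertion is now the group completion theorem \cite{MS}.
\end{proof}

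\section{The space of germs}\label{sec:germs}

It remains to identify $|\cY|$. Complete intersection singularities have arbitrarily many moduli, but we show that the space of all of them retains only the normal bundle.

\begin{thm}\label{thm:germs}
There is an equivalence $|\cY|\simeq\MU(n)$ under which the scanning map becomes $\PT$.
\end{thm}

Let $\cD\subset\cY$ be the subsheaf of germs such that $0\in Z_\tau$ for all $\tau$. It carries a rank $n$ vector bundle with fibres $I_\tau/\m I_\tau$, where $\m=\m_0$. This bundle is locally pulled back from the Hilbert scheme. Let $\nu$ be its dual, and let $\widetilde\cD\to\cD$ be its bundle of frames.

\begin{prop}\label{prop:contr}
The space $|\widetilde\cD|$ is contractible. Consequently $\nu$ induces an equivalence $|\cD|\simeq BU(n)$.
\end{prop}

\begin{proof}
Let $V_M^\circ$ be the space of polynomial maps $f\colon\C^n\to\C^n$ of degree at most $M$ for which $0$ is an isolated zero. It is Zariski open in a vector space, hence connected. Near $V_M^\circ\times\{0\}$, the universal zero scheme is flat and quasi-finite over $V_M^\circ$, so it defines a germ of a family. The components of $f$ give a frame. We obtain compatible maps $V_M^\circ\to\widetilde\cD$.

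By (S3), it suffices to show that every section of $\widetilde\cD$ over a sphere $T$ is pulled back along a smooth map $T\to V_M^\circ$, and that this map becomes nullhomotopic when $M$ is increased.

Near a point $(Z,0)$, the universal ideal on the Hilbert scheme has $n$ generators that are polynomial in $z$. Pull them back to the members $T_\alpha$ of a finite cover of $T$. After multiplying by a matrix depending smoothly on $\tau$, we get tuples $f^\alpha$ whose classes in $I_\tau/\m I_\tau$ form the given frame. Put $f=\sum_\alpha\rho_\alpha f^\alpha$ for a partition of unity $(\rho_\alpha)$.

Near $(\tau,0)$ with $\tau\in T_\alpha\cap T_\beta$, we have $f^\beta=g^\beta f^\alpha$ for a smooth, fibrewise holomorphic matrix $g^\beta$. This is because both tuples come from generators of the universal ideal. The two frames agree, so $g^\beta(\tau,0)=1$. It follows that near $(\tau,0)$ the tuple $f$ is an invertible matrix times $f^\alpha$. So $f$ cuts out the given germ and induces the given frame. It is the required map $T\to V^\circ_M$.

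By compactness there is $N\geq M$ such that $\m^N\subset I_\tau$ in the local ring at $0$, for all $\tau$. Put $h=(z_1^{N+1},\dots,z_n^{N+1})$. For $u\in[0,1]$, the tuple $f_\tau+uh$ generates $I_\tau$ at $0$ by Nakayama's lemma. The tuple $uf_\tau+h$ has only finitely many zeros, because its leading terms have no common zero except the origin. These two homotopies contract $f$ to the constant map $h$ inside $V^\circ_{N+1}$.

Finally, $|\cD|$ is the homotopy quotient of $|\widetilde\cD|$ by $\mathrm{GL}_n(\C)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:germs}]
Let $\cY^\circ\subset\cY$ be the subsheaf of germs that avoid $0$. Such a germ is empty, so $\cY^\circ$ is a point. We will present $\cY$, $\cY^\circ$ and $\cD$ simultaneously as homotopy colimits of manifolds.

Let $\cB(T)$ be the set of families on $T\times\{|z|<1\}$. The sheaf $\cY$ is the filtered colimit of the analogous sheaves for smaller balls. The restriction maps are homotopic to isomorphisms given by homotheties. So $\cB\to\cY$ is an equivalence.

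For $r\in(0,1)$, let $\cB_r$ be the open subsheaf of families that avoid the sphere of radius $r$. These subsheaves cover $\cB$. For $S=\{r_0<\dots<r_q\}$, the sheaf $\cB_S$ is the product of the manifold
\[Y_S=\CI\bigl(\{z:\ |z|<r_q,\ |z|\notin S\}\bigr)\]
with a sheaf recording the part in $|z|>r_q$. The second factor is contracted by expanding from the origin. By (S2), we get $|\cY|\simeq\hocolim_SY_S$.

Let $D_S\subset Y_S$ be the submanifold of schemes containing $0$. Every homotopy used so far preserves the condition $0\in Z$ and its negation. So the same argument gives
\[|\cD|\simeq\hocolim_SD_S,\qquad|\cY^\circ|\simeq\hocolim_S\,(Y_S\setminus D_S).\]
The transition maps $Y_{S'}\to Y_S$ are submersions, and the preimage of $D_S$ is $D_{S'}$. For a closed submanifold $D\subset Y$, the cofibre of $Y\setminus D\to Y$ is the Thom space of the normal bundle. This identification is natural for transverse maps, by deformation to the normal bundle. Passing to homotopy colimits and using Proposition~\ref{prop:contr}, we obtain
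\[|\cY|\simeq\operatorname{cofib}(|\cY^\circ|\to|\cY|)\simeq\mathrm{Th}(\nu\to|\cD|)\simeq\MU(n).\]

The scanning map is adjoint to the map of pairs $(T,T\setminus\cZ_d)\to(\cY,\cY^\circ)$, where $T=\CI_d(\C^n)\times\C^n$. This map lifts to $\cB$. Pulling back the cover gives open sets $T_S\subset T$ and maps $T_S\to Y_S$. These are transverse to $D_S$, with preimage $\cZ_d\cap T_S$. By the same naturality, the induced map to $\MU(n)$ is the Pontryagin--Thom collapse of $\cZ_d$.
\end{proof}

We can now prove the first two results of the introduction.

\begin{proof}[Proof of Theorem~\ref{A}]
By Theorems~\ref{thm:scan} and~\ref{thm:germs}, the maps $\PT$ identify $\operatorname{colim}_dH_*(\CI_d(\C^n))$ with the homology of a component of $\Omega^{2n}\MU(n)$. Theorem~\ref{thm:stab} then shows that the relative homology of $\PT$ vanishes in degrees $\leq i$ when $d\geq d_n(i)$.

The source of $\PT$ is simply connected. The target is a component of a loop space and has $H_1=0$, so it is simply connected too. The relative Hurewicz theorem concludes the proof.
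\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Passing from $\C^n$ to $\C^{n+1}$ adds a trivial line to the normal bundle of $\cZ_d$. So the maps $\PT$ are compatible, up to homotopy, with the maps $\Omega^{2n}\MU(n)\to\Omega^{2n+2}\MU(n+1)$. They induce a map of telescopes $\FSyn_d(\C)\to\Omega^\infty_d\MU$. For $d\geq d_\infty(i)$, this is a sequential colimit of $i$-connected maps, hence $i$-connected.

The integral homology of $\Omega^\infty_0\MU$ is torsion-free by Wilson's theorem \cite{Wil}. Its rational homology is the free commutative algebra on $\pi_{>0}\MU\otimes\Q$, which has dimension $P(q)$ in degree $2q$ and vanishes in odd degrees.
\end{proof}

\begin{ex}
For $n=1$, the space $\CI_d(\C)\cong\C^d$ is contractible, as are the components of $\Omega^2\C P^\infty$.

For $n=2$, the reduced rational cohomology of $\MU(2)$ is the ideal $(c_2)\subset\Q[c_1,c_2]$. It is generated by the classes $y_k=c_2c_1^k$, and the first relation is $y_1^2=y_0y_2$, in degree $12$. Hence $\pi_{11}\MU(2)\otimes\Q\neq0$, and $H^7(\CI_d(\C^2);\Q)\neq0$ for all large $d$. So the evenness in Theorem~\ref{B} does not hold for the Hilbert schemes of a fixed affine space in general.
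\end{ex}

\section{Comparison with the motivic infinite loop space}\label{sec:mot}

In this section we prove Theorem~\ref{C}. Write $W=\Omega^\infty_{\mathbb T}\MGL$, regarded as a motivic space over $\C$. We use two known results.
\begin{enumerate}
\item There is a map $\Z\times\Hilb^\lci_\infty(\A^\infty)\to W$ that induces an equivalence of motives \cite[Theorem 1.1]{BEHKSY}. Here $\Hilb^\lci_\infty(\A^\infty)$ is the colimit in $n$ and $d$, where $d$ increases by adding a disjoint point.
\item The integral homology of the spaces $\Omega^\infty\Sigma^{2k}\MU$, $k\in\Z$, is generated as a Hopf ring by the classes of the elements of $\pi_*\MU$ and the images of the fundamental classes of the $\C P^j$ under the complex orientation \cite{RW}.
\end{enumerate}
The two products of the Hopf ring are induced by the sum and the product of cobordism classes. So (2) implies that $H_*(\Omega^\infty_0\MU)$ is spanned by classes $\alpha_*[X]$, where $X$ is a product of projective spaces and $\alpha\in\MU^0(X)$ restricts to zero on a point.

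\begin{proof}[Proof of Theorem~\ref{C}]
Let $E$ be the motive of $\Hilb^\lci_\infty(\A^\infty)$. By (1), we may regard it as the degree zero summand of the motive of $W$. By Theorem~\ref{B}, its Betti homology $H_*(E)$ is isomorphic to $H_*(\Omega^\infty_0\MU)$, which is finitely generated in each degree.

Complex realization commutes with suspension spectra and takes $\MGL$ to $\MU$. By adjunction we get a map $\gamma\colon W(\C)\to\Omega^\infty\MU$. It is additive and preserves $1$, so it induces
\[\gamma_*\colon H_*(E)\to H_*(\Omega^\infty_0\MU).\]

Let $X$ and $\alpha$ be as above. The class $\alpha$ is a polynomial in the hyperplane classes, with coefficients in $\pi_*\MU$. That ring is generated by the coefficients of its formal group law, so $\alpha$ lifts to $\MGL^{0,0}(X)$. In other words, it lifts to a map $X\to W$ of degree zero. Hence $\gamma_*$ is surjective. In each degree it is a surjection between isomorphic finitely generated abelian groups, so it is bijective.

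It follows that $H_*(E)$ is free, even, and spanned by the images of the fundamental classes of the varieties $X$. If $X$ has dimension $q$, its fundamental class is the realization of a map from $\Z(q)[2q]$ to the motive of $X$. So every element of $H_{2q}(E)$ is the realization of a map $\Z(q)[2q]\to E$. Choosing a basis of each $H_{2q}(E)$ gives the required map.
\end{proof}

\begin{rmk}
The proof also shows that $\gamma$ is a homology isomorphism between group-like $H$-spaces, hence an equivalence. Thus complex realization does commute with $\Omega^\infty$ on $\MGL$.
\end{rmk}

\section{$p$-perfection via the Frobenius telescope}\label{sec:perf}

We recall two results of \cite[\S\S1--2]{RY} about a commutative monoid $M$ in spaces. First, if no fundamental group of $M$ has a nontrivial perfect subgroup, then $M[\frac1p]$ is the telescope of $M\xrightarrow{p}M\xrightarrow{p}\cdots$. Second, if $M$ is locally monogenic, for example if $\pi_0M=\N$, then every nonzero component of $M[\frac1p]$ is equivalent to a component of $M^{\mathrm{gp}}[\frac1p]$.

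\begin{proof}[Proof of Theorem~\ref{D}]
Let $B$ be a small ball around $(0,\dots,0,1)$. On $\CI_d(B)$, the map $\varphi$ is the disjoint union of the images under $p$ holomorphic embeddings $B\to\C^n$ with disjoint images. Shrink these embeddings towards their centres, linearize them, and use that $\mathrm{GL}_n(\C)$ is connected. This deforms them into composites of homotheties and translations, keeping their images disjoint. So $\varphi$ is homotopic to the $p$-fold sum in the monoid $\CI(\C^n)$.

Under the group completion map $\PT$, this sum corresponds to the $p$-th power map of $\Omega^{2n}\MU(n)$. The connectivity of $\PT$ on $\CI_{p^k}(\C^n)$ tends to infinity with $k$, by Theorem~\ref{A}. So the telescope along $\varphi$ is the telescope of the $p$-th power map on the connected loop space $\Omega^{2n}_0\MU(n)$. This is its localization away from $p$.

Now let $M=\FSyn(\C)$. We have $\pi_0M=\N$, and the components of $M$ are simply connected by Theorem~\ref{thm:stab}. By the first result above, $M[\frac1p]$ is the $p$-telescope of $M$. By the group completion theorem, the simply connected space $\hocolim_d\FSyn_d(\C)$ is a component of $M^{\mathrm{gp}}$. By Theorem~\ref{B}, this space is $\Omega^\infty_0\MU$. The second result above now identifies the nonzero components of $M[\frac1p]$.
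\end{proof}

\begin{thebibliography}{BEHKSY}
\small

\bibitem[BEHKSY]{BEHKSY} T.~Bachmann, E.~Elmanto, M.~Hoyois, A.~A.~Khan, V.~Sosnilo and M.~Yakerson, \emph{On the infinite loop spaces of algebraic cobordism and the motivic sphere}, \'Epijournal G\'eom. Alg\'ebrique \textbf{5} (2021).

\bibitem[BNV]{BNV} U.~Bunke, T.~Nikolaus and M.~V\"olkl, \emph{Differential cohomology theories as sheaves of spectra}, J. Homotopy Relat. Struct. \textbf{11} (2016).

\bibitem[EHKSY]{EHKSY} E.~Elmanto, M.~Hoyois, A.~A.~Khan, V.~Sosnilo and M.~Yakerson, \emph{Modules over algebraic cobordism}, Forum Math. Pi \textbf{8} (2020).

\bibitem[GRW]{GRW} S.~Galatius and O.~Randal-Williams, \emph{Monoids of moduli spaces of manifolds}, Geom. Topol. \textbf{14} (2010).

\bibitem[HJNTY]{HJNTY} M.~Hoyois, J.~Jelisiejew, D.~Nardin, B.~Totaro and M.~Yakerson, \emph{The Hilbert scheme of infinite affine space and algebraic K-theory}, arXiv:2002.11439.

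\bibitem[Kaz]{Kaz} M.~Kazarian, \emph{Multisingularities, cobordisms, and enumerative geometry}, Russian Math. Surveys \textbf{58} (2003).

\bibitem[KMT]{KMT} A.~Kupers, J.~Miller and T.~Tran, \emph{Homological stability for symmetric complements}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem[McD]{McD} D.~McDuff, \emph{Configuration spaces of positive and negative particles}, Topology \textbf{14} (1975).

\bibitem[MS]{MS} D.~McDuff and G.~Segal, \emph{Homology fibrations and the ``group-completion'' theorem}, Invent. Math. \textbf{31} (1976).

\bibitem[MW]{MW} I.~Madsen and M.~Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. \textbf{165} (2007).

\bibitem[RS]{RS} R.~Rim\'anyi and A.~Sz\H{u}cs, \emph{Pontrjagin--Thom-type construction for maps with singularities}, Topology \textbf{37} (1998).

\bibitem[RW]{RW} D.~C.~Ravenel and W.~S.~Wilson, \emph{The Hopf ring for complex cobordism}, J. Pure Appl. Algebra \textbf{9} (1977).

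\bibitem[RY]{RY} M.~Ramzi and M.~Yakerson, \emph{$p$-perfection and group completion of $\mathbb E_\infty$-monoids}, arXiv preprint (2025).

\bibitem[Seg73]{Seg73} G.~Segal, \emph{Configuration-spaces and iterated loop-spaces}, Invent. Math. \textbf{21} (1973).

\bibitem[Seg79]{Seg79} G.~Segal, \emph{The topology of spaces of rational functions}, Acta Math. \textbf{143} (1979).

\bibitem[Wil]{Wil} W.~S.~Wilson, \emph{The $\Omega$-spectrum for Brown--Peterson cohomology, Part I}, Comment. Math. Helv. \textbf{48} (1973).

\end{thebibliography}

\end{document}
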